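\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,bottom=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Nodd}{\N_{\mathrm{odd}}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Breathers in almost every periodic medium]{Breathers for semilinear wave equations in almost every continuous periodic medium}
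\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35L71, 35B10; Secondary: 34L40, 37K55, 47B80}
\keywords{semilinear wave equation, breathers, periodic media, prevalence, localization, small divisors}

\begin{abstract}
We study breathers, i.e., real-valued, time-periodic and spatially localized solutions, of $V(x)u_{tt}-u_{xx}+q(x)u=\Gamma(x)u^p$ with periodic $V,q$ and an odd integer $p\geq3$. The known examples rely on potentials $V$ which are designed so that all odd multiples of one particular frequency lie in spectral gaps. We show that in rough media no design is needed. For every period $T>0$ and almost every positive, continuous, periodic $V$, in the sense of prevalence, there are infinitely many exponentially localized $T$-periodic breathers. Moreover, almost every such $V$ carries breathers of almost every period. In the H\"older class $C^r$ with $r<1/2$, almost every $V$ has breathers with all harmonics in gaps for a set of frequencies of positive measure, whereas for $r>1/2$ and $q=0$ no $V$ has this property. The proof shows that high-frequency waves undergo Anderson localization inside a single periodicity cell, and continues a localized mode to a breather by an iteration with small divisors.
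\end{abstract}

\maketitle

\section{Introduction and results}

This paper is concerned with the semilinear wave equation
\begin{equation}\label{eq}
V(x)u_{tt}-u_{xx}+q(x)u=\Gamma(x)u^p\quad\text{in }\R\times\R,
\end{equation}
where $V$ is $1$-periodic and bounded between two positive constants. The other data are fixed throughout and satisfy:
\begin{itemize}
\item[(H1)] $p\geq3$ is an odd integer, and $q\in L^\infty(\R)$ is $1$-periodic and nonnegative;
\item[(H2)] $\Gamma\in L^\infty(\R)$, and on some open interval either $\Gamma$ or $-\Gamma$ has a positive essential infimum.
\end{itemize}
The model case is $V(x)u_{tt}-u_{xx}=\pm u^3$. We seek spatially localized solutions of the form
\begin{equation}\label{ansatz}
u(x,t)=\sum_{k\in\Nodd}u_k(x)\cos(k\omega t),\qquad \Nodd=\{1,3,5,\dots\}.
\end{equation}
On the $k$-th mode the left-hand side of \eqref{eq} acts as $V(A-k^2\omega^2)$, where
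$$
A:=\frac1{V(x)}\Bigl(-\frac{d^2}{dx^2}+q(x)\Bigr)
$$
is self-adjoint in $L^2(\R,V\,dx)$. A harmonic in the spectrum of $A$ is expected to radiate, so one asks for
\begin{equation}\label{gap}
k^2\omega^2\notin\sigma(A)\quad\text{for all }k\in\Nodd .
\end{equation}
These are infinitely many conditions on the single number $\omega$. They have been met by designing $V$ for the purpose, and breathers are accordingly regarded as rare. We prove that among continuous periodic media they are the rule.

\begin{Definition}\label{def}
A gap breather with frequency $\omega>0$ is a real-valued, Lipschitz continuous distributional solution of \eqref{eq} of the form \eqref{ansatz} such that $u_1\not\equiv0$, \eqref{gap} holds, and $|u(x,t)|\leq Ce^{-c|x|}$ for some $C,c>0$. The set of all frequencies of gap breathers is denoted by $\mc F(V)$.
\end{Definition}

Since $u_1\not\equiv0$, the minimal period is $2\pi/\omega$. Hence different frequencies give different solutions.

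For ``almost every'' we use the standard translation invariant notion of Christensen \cite{Chr} and Hunt, Sauer, Yorke \cite{HSY}. A subset of a Banach space $X$ is \emph{prevalent} if it contains a Borel set $S$ for which there is a compactly supported probability measure $\mu$ on $X$ with $\mu(S-f)=1$ for all $f\in X$. In finite dimensions this means full Lebesgue measure. Prevalent sets are dense, and countable intersections of them are prevalent. We say that a property holds for \emph{almost every continuous $V$}, respectively for \emph{almost every $V$ of class $C^r$}, if it holds whenever $\log V$ lies in a prevalent subset of the space $C_{\per}$, respectively $C^r_{\per}$, of $1$-periodic functions.

\begin{Theorem}\label{main}
Assume (H1), (H2).
\begin{itemize}
\item[(a)] Let $T>0$ be arbitrary. For almost every continuous $V$, equation \eqref{eq} has infinitely many $T$-periodic gap breathers.
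\item[(b)] Almost every continuous $V$ has the following property: for Lebesgue-almost every $T>0$ there are infinitely many $T$-periodic gap breathers.
\item[(c)] If $0<r<\frac12$, then $\mc F(V)$ has positive Lebesgue measure for almost every $V$ of class $C^r$.
\item[(d)] If $r>\frac12$ and $q=0$, then $\mc F(V)$ has measure zero for every $V$ of class $C^r$.
\end{itemize}
\end{Theorem}

Parts (a)--(c) come from a result on an explicit random perturbation. Let $V_0\in L^\infty(\R)$ be any $1$-periodic function with positive essential infimum, for instance $V_0\equiv1$. Let $\Lambda(x)=\max\{0,1-|2x-1|\}$, let $\varepsilon>0$, and let $X_{m,l}$ be independent and uniformly distributed on $[-\varepsilon,\varepsilon]$. We put
\begin{equation}\label{random}
V=V_0e^{\xi},\qquad \xi(x)=\sum_{m=0}^\infty\sum_{l=0}^{2^m-1}2^{-rm}X_{m,l}\,\Lambda(2^mx-l)\quad(0\leq x\leq1),
\end{equation}
with $\xi$ extended periodically. For $0<r<1$ every realization satisfies $\|\xi\|_{C^r}\leq C_r\varepsilon$.

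\begin{Theorem}\label{main2}
Assume (H1), (H2) and let $V$ be given by \eqref{random} with $0<r<\frac12$. There are $C,c>0$ such that almost surely, for all large $m$, there is an interval $I_m\subset[2^{m-1},C2^m]$ of positive length with
$$
|I_m\setminus\mc F(V)|\leq2^{-cm}|I_m|.
$$
There is $r_0=r_0(p)>0$ such that for $r<r_0$ one can in addition achieve $|I_m|\to\infty$.
\end{Theorem}

\begin{Remark}
(i) Both signs of $\Gamma$ are allowed, $\Gamma$ need not be periodic, no symmetry is assumed, and $\varepsilon$ may be arbitrarily small.\\
(ii) The breathers in (a) and (b) have minimal periods $T/j$ for infinitely many $j\in\N$. We do not claim that $T$ itself is a minimal period.\\
(iii) Part (d) shows that the exponent $\frac12$ in (c) is optimal. It is a statement about \eqref{gap} and does not exclude breathers with harmonics inside the spectrum. The case $r=\frac12$ is left open.
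\end{Remark}

The construction gives more regularity than Definition~\ref{def} requires.

\begin{Corollary}\label{reg}
The breathers constructed in Theorems~\ref{main} and \ref{main2} are smooth in $t$, with $\partial_t^su\in H^2\cap W^{2,\infty}$ on $\R\times(0,2\pi/\omega)$ for all $s\in\N_0$. In particular they have finite energy and satisfy \eqref{eq} almost everywhere.
\end{Corollary}

\medskip

For constant coefficients the basic example is the sine-Gordon breather, and the rigidity theorems of Denzler \cite{Den} and Birnir, McKean, Weinstein \cite{BMW} show how fragile it is. Breathers in a periodic medium were first found by Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS}, for specially chosen step potentials. Hirsch and Reichel \cite{HR}, whose paper is the starting point of ours, introduced a variational approach. They treated Dirac combs, steps with matched travel times, and potentials obtained from the inverse spectral theory of \cite{CW}. Henninger, Ohrem and Reichel \cite{HOR} extended this approach to all exponents $p>1$ and to certain nonperiodic media, assuming that the numbers $k\omega$ keep a uniform distance from $\sqrt{\sigma(A)}$. In the examples of these papers the frequency is tied to the medium by exact relations. Without a gap condition, Mandel and Scheider \cite{MS} obtained weakly localized breathers in higher dimensions. We know of no earlier existence result for a typical periodic medium.

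\smallskip

Our mechanism is the following. At frequency $\Omega$ one period contains about $\Omega$ wavelengths, and on the scale of one wavelength the potential \eqref{random} fluctuates by $\Omega^{-r}$. If $r<\frac12$, waves are therefore localized on a length of about $\Omega^{2r-1}\ll1$, and the high spectral bands are extremely thin. Thus \eqref{gap} holds for most large $\omega$. However, the harmonics no longer keep a uniform distance from the spectrum, and we replace the variational method by a small divisor argument.

Several ingredients have a history. Castro and Zuazua \cite{CZ} constructed H\"older continuous densities with strongly concentrated quasimodes. Our growth estimate for transfer matrices uses the $L^2$-method of Furstenberg \cite{Fur}, in the quantitative spirit of Shubin, Vakilian, Wolff \cite{SVW}. Deducing level spacing in one dimension from Wegner's estimate \cite{Weg} on two subintervals is an idea of Klopp \cite{Klo2} and Bourgain \cite{Bou}, and the comparison of gradients of eigenvalues follows \cite{Klo1}. Localized modes were continued to periodic solutions by Albanese, Fr\"ohlich and Spencer \cite{AF,AFS} on random lattices and by MacKay and Aubry \cite{MA} on weakly coupled ones. Iterations on growing Galerkin spaces with exclusion of parameters go back to Craig and Wayne \cite{CrW}; for the use of eigenvalue variation in this context see Berti and Bolle \cite{BB}.

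\medskip

Section~\ref{sec:spec} shows that transfer matrices are large and bands are thin. In Section~\ref{sec:loc} we find a localized, nonresonant linear mode. Section~\ref{sec:frame} sets up the nonlinear problem and solves a Galerkin truncation of it. In Section~\ref{sec:it} we remove the truncation and prove the existence results. The Appendix contains the proof of Theorem~\ref{main}(d). We use Floquet theory as in \cite{Eas} and analytic perturbation theory as in \cite{Kat}.

\section{Spectral analysis of the periodic operator}\label{sec:spec}

Until the end of the proof of Theorem~\ref{main2}, $V$ is given by \eqref{random} with $0<r<\frac12$. Constants $C,c>0$ may depend on the fixed data. In particular $c\leq V\leq C$ for all realizations. The support of $\Lambda(2^m\cdot-l)$ is called a \emph{cell of level $m$}.

For $\Omega\geq1$ let $M_\Omega(a,b)\in SL_2(\R)$ be the matrix which maps $(y,y'/\Omega)(a)$ to $(y,y'/\Omega)(b)$ for all solutions of
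\begin{equation}\label{ode}
-y''+qy=\Omega^2Vy .
\end{equation}
It is bounded for $|b-a|\leq C/\Omega$. With the discriminant $\Delta(\Omega)=\tr M_\Omega(0,1)$ we have $\Omega^2\in\sigma(A)$ if and only if $|\Delta(\Omega)|\leq2$.

\begin{Lemma}\label{growth}
For $\Omega\geq1$ and $0\leq b-a\leq1$ we have
$$
\EE\,\|M_\Omega(a,b)\|^{-1}\leq Ce^{-c\Omega^{1-2r}(b-a)},\qquad \PP\bigl(|\Delta(\Omega)|\leq3\bigr)\leq Ce^{-c\Omega^{1-2r}} .
$$
\end{Lemma}

\begin{proof}
We may assume that $\Omega$ is large. Choose $m$ with $\theta/2<2^{-m}\Omega\leq\theta$, where $\theta>0$ is a small constant, and put $\alpha=2^{-rm}$. A \emph{block} is a union of three adjacent cells of level $m$. Select $J\geq c\Omega(b-a)-2$ non-overlapping blocks in $[a,b]$ and condition on all random variables except the $3J$ variables of level $m$ which belong to them. The transfer matrices of the blocks are then independent, and those of the remaining pieces are fixed.

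\emph{Step 1: the law of one block.} On a block $V=\tilde V\exp(\sum_{i=1}^3s_i\Lambda_i)$, where $\Lambda_i$ are the three hat functions and $s$ is uniform in $[-\alpha\varepsilon,\alpha\varepsilon]^3$. In the variable $z=\Omega x$ the block has length between $\frac32\theta$ and $3\theta$. Its transfer matrix $g(s)$ is smooth in $s$ with uniform bounds. Let $y_1,y_2$ be the canonical fundamental system at the left end for $s=0$. Variation of constants gives
$$
g(0)^{-1}\partial_{s_i}g(0)=\int\Lambda_i\tilde V\begin{pmatrix}y_1y_2&y_2^2\\-y_1^2&-y_1y_2\end{pmatrix}dz .
$$
For small $\theta$ we have $\frac12\leq y_1\leq2$, so $\zeta=y_2/y_1$ satisfies $\zeta'=y_1^{-2}\geq\frac14$. Up to sign, the determinant of these three traceless matrices, viewed as vectors in $\R^3$, is
$$
\iiint\prod_{i=1}^3(\Lambda_i\tilde Vy_1^2)(z_i)\prod_{i<j}\bigl(\zeta(z_j)-\zeta(z_i)\bigr)\,dz_1dz_2dz_3\geq c .
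$$
So $s\mapsto g(s)$ is a diffeomorphism near $0$, with uniform bounds. Hence the law of $g$ has a density at most $C\alpha^{-3}$ with respect to Haar measure. Moreover, there is a ball $\mc U$ of radius $c\alpha$ about the identity such that the density is at least $c\alpha^{-3}$ on $g(0)\,\mc U\,\mc U$.

\emph{Step 2: a contraction.} Let $U(g)F=F\circ g^{-1}$ be the unitary representation of $SL_2(\R)$ on $L^2(\R^2)$, and let $h_\pm$ be the upper and the lower unit shear. We claim that
\begin{equation}\label{noinv}
\max_\pm\|U(h_\pm)F-F\|\geq c\quad\text{whenever }\|F\|=1 .
\end{equation}
Otherwise the images of a sequence of measures $|F_j|^2dx$ on the projective line would converge to a probability measure invariant under both shears. But the only invariant probability measure of a shear is the point mass at its fixed line, and the two lines differ.

Let $\|F\|=1$, $\bar F=\EE\,U(g)F$ and $\beta^2=1-\|\bar F\|^2=\EE\|U(g)F-\bar F\|^2$. For $h\in\mc U$ and any $g$,
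$$
\|U(h)F-F\|\leq\|U(gh)F-\bar F\|+\|U(g)F-\bar F\| .
$$
Averaging over $g\in g(0)\,\mc U$ with the bi-invariant Haar measure, we get $\|U(h)F-F\|\leq C\beta$ from Step~1. Since $h_\pm$ is a product of at most $C/\alpha$ elements of $\mc U$, \eqref{noinv} yields $\beta\geq c\alpha$. Thus $\|\EE\,U(g)\|\leq1-c\alpha^2$.

\emph{Step 3: conclusion.} Let $F$ be the normalized indicator function of the unit disc. For $M\in SL_2(\R)$ the disc and its image under $M$ both contain an ellipse with semi-axes $1$ and $\|M\|^{-1}$. Hence $\|M\|^{-1}\leq\langle U(M)F,F\rangle$. By independence $\EE\|M_\Omega(a,b)\|^{-1}\leq(1-c\alpha^2)^J$, which is the first estimate.

Next write $\Delta(\Omega)=\tr(M'g)$, where $g$ belongs to the first block of $[0,1]$, and condition on everything except the three variables of this block. The matrix $g$ and the tangent space of $SL_2(\R)$ at $g$ span all $2\times2$-matrices. So a linear form $f$ of norm one, restricted to $SL_2(\R)$, satisfies $|f|+|df|\geq c$ on any fixed compact set. There the set $\{g:|\tr(M'g)|\leq3\}$ therefore has Haar measure at most $C\|M'\|^{-1}$. By Step~1 we get $\PP(|\Delta(\Omega)|\leq3)\leq C\alpha^{-3}\EE\|M'\|^{-1}$, and the second estimate follows from the first.
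\end{proof}

From now on we fix exponents $2r<\kappa<\kappa'<1$. Let $Z$ be the random set of all $\Omega\geq1$ such that
\begin{equation}\label{Z}
|\Delta(\Omega)|\leq3\qquad\text{or}\qquad\min_x\bigl\|M_\Omega\bigl(x,x+\tfrac12\Omega^{\kappa-1}\bigr)\bigr\|\leq e^{(\log\Omega)^2}.
\end{equation}
It contains every $\Omega\geq1$ with $\Omega^2\in\sigma(A)$.

\begin{Lemma}\label{thin}
Almost surely $\int_Z\Omega^j\,d\Omega<\infty$ for all $j\in\N$.
\end{Lemma}

\begin{proof}
Up to a constant factor, the minimum in \eqref{Z} can be taken over a grid of $O(\Omega)$ points. Lemma~\ref{growth} and Markov's inequality give $\PP(\Omega\in Z)\leq C\exp(-c\Omega^{\kappa-2r})$. By Fubini's theorem each integral has finite expectation.
\end{proof}

\section{Localized and nonresonant modes}\label{sec:loc}

Let $x_*$ be a dyadic rational in the interval from (H2), and let $R=2^m$ be large. We pass to units in which frequency $R$ becomes frequency $1$. The substitution $u(x,t)=R^{2/(p-1)}\tilde u(R(x-x_*),Rt)$ preserves the form of \eqref{eq} and replaces the coefficients by
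$$
V(x_*+x/R),\qquad R^{-2}q(x_*+x/R),\qquad \Gamma(x_*+x/R).
$$
We keep the names $V,q,\Gamma,A,u$, so \emph{the medium now has period $R$}. The dyadic intervals of length $h=2^{-j}\leq1$ are cells, and their hat functions have amplitude $\alpha_h=(h/R)^r$. We set
\begin{equation}\label{scales}
\ell=R^\kappa,\qquad n=\lceil R^{\kappa'}\rceil,\qquad B=[0,n],\qquad d=n^{3p},\qquad K=n^2d .
\end{equation}
Thus $B$ is much longer than $\ell$ and much shorter than a period, and $\Gamma$ has a fixed sign on $B$. All $L^2$-norms, inner products and integral kernels refer to the measure $V\,dx$.

Let $A_I$ be the Dirichlet realization of $A$ on a bounded interval $I$. By the min-max principle its $i$-th eigenvalue lies between $c(i/|I|)^2$ and $C(i/|I|)^2+C$. We fix a constant $E_1$ such that $A_B$ always has at least $n$ eigenvalues in $[1,E_1]$.

\begin{Lemma}\label{nonres}
There is an absolute constant $L\geq10$ such that, for large $R$ and with probability at least $1-C/K$,
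\begin{equation}\label{nr}
|\lambda'-k^2\lambda|\geq K^{-L}
\end{equation}
for all $\lambda\in\sigma(A_B)\cap[1,E_1]$, $\lambda'\in\sigma(A_B)$ and odd $k\leq K$ with $(\lambda',k)\neq(\lambda,1)$.
\end{Lemma}

\begin{proof}
Let $\mu$ be a Dirichlet eigenvalue on a subinterval of $B$ with normalized eigenfunction $\phi$. If $X$ is the variable of a cell of length $h$ with hat function $\Lambda_X$, then
\begin{equation}\label{HF}
\partial_X\log\mu=-\alpha_h\int\Lambda_X\phi^2V\,dx .
\end{equation}

\emph{Step 1: level spacing.} Let $E_2=4E_1K^2$. Choose a dyadic $h\geq c/K$ so small that intervals of length at most $2h$ have no Dirichlet eigenvalue below $2E_2$. For $hK$ small, solutions with energy at most $2E_2$ are close to affine functions on two adjacent cells. Their squared $L^2$-norm on both cells is then bounded by $C\int\Lambda_X\phi^2V\,dx$, where $X$ belongs to either cell.

Suppose that $A_B$ has two eigenvalues in an interval $Y\subset[\frac12,E_2]$ of length $\delta$. An additional Dirichlet condition at a point $z$ restricts the form domain by one dimension. By interlacing, $A_{[0,z]}$ or $A_{[z,n]}$ has an eigenvalue in $Y$. Let $l\geq0$ be the largest integer for which $A_{[lh,n]}$ has an eigenvalue $\mu'\in Y$. Then $(l+1)h<n$, the operator $A_{[0,(l+1)h]}$ has an eigenvalue $\mu\in Y$, and so $l\geq1$.

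Fix $l$ and the indices of $\mu$ and $\mu'$; there are at most $C(nK)^3$ choices. Condition on all variables except those of the $l$ cells of length $h$ in $[0,lh]$. This fixes $\mu'$. By \eqref{HF}, $\mu$ is nonincreasing in the direction $(1,\dots,1)$ of the cube $[-\varepsilon,\varepsilon]^l$, with derivative at most $-c\alpha_h\leq-c/K$ as long as $\mu\in[\frac12,E_2]$. On each line in this direction our event thus occupies a parameter set of length at most $CK\delta$. The lines enter the cube through $l\leq CnK$ faces, so the conditional probability is at most $CnK^2\delta$. The total probability is at most $CK^9\delta$. Hence, with probability at least $1-C/K$,
\begin{equation}\label{spacing}
\text{the eigenvalues of $A_B$ in $[\tfrac12,E_2]$ are $K^{-10}$-separated.}
\end{equation}
This settles the case $k=1$.

\emph{Step 2: transversality.} Let $\lambda\in[1,E_1]$ and $\lambda'\in[8\lambda,E_2/2]$ be eigenvalues of $A_B$ with normalized eigenfunctions $\phi,\psi$. We may assume $\max\phi=\max|\phi|=:b$, and we have $b^2\geq c/n$. Since $|\phi''|\leq Cb$, there is an interval of length $c$ on which $\phi\geq b/2$. Suppose that $||\psi|-\phi|\leq\theta b$ on this interval, with a small constant $\theta$. Then $\psi$ has a fixed sign there, say positive, and
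$$
(\phi-\psi)''=q(\phi-\psi)+V(\lambda'\psi-\lambda\phi)\geq cb .
$$
For small $\theta$ this contradicts $|\phi-\psi|\leq\theta b$. Thus $|\psi^2-\phi^2|\geq c/K$ at some point. The function $\psi^2-\phi^2$ has Lipschitz constant at most $CK^2$, so a bound of the same form holds on a whole cell of a fixed length $h'\approx cK^{-3}$. By \eqref{HF}, the variable $X$ of this cell and the function $f=\log\lambda'-\log\lambda$ satisfy $|\partial_Xf|\geq cK^{-6}$.

\emph{Step 3: the case $k\geq3$.} In this step $K^{O(1)}$ denotes powers with absolute exponents. If $X$ is changed by $s$, the reciprocal eigenvalues become the eigenvalues of $A_B^{-1/2}\exp(s\alpha_{h'}\Lambda_X)A_B^{-1/2}$. This family is entire in $s$, and $\|A_B^{-1}\|\leq Cn^2$. At a configuration which satisfies \eqref{spacing} and the assumptions of Step~2, the eigenvalues $1/\lambda,1/\lambda'$ are isolated by $K^{-O(1)}$. By Cauchy's estimates $|\partial_X^2f|\leq K^{O(1)}$ for $|s|\leq K^{-O(1)}$. So $|\partial_Xf|\geq cK^{-6}$ persists for $|s|\leq K^{-O(1)}$.

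Now suppose that \eqref{spacing} holds and $|\lambda'-k^2\lambda|\leq\delta\leq1$ with $3\leq k\leq K$. Then Step~2 applies, and $|f-\log k^2|\leq\delta$. Fix $k$, the indices of $\lambda,\lambda'$ and the cell from Step~2; there are $K^{O(1)}$ choices. Condition on all variables except $X$, and divide its range into $K^{O(1)}$ intervals which are so short that $|\partial_Xf|\geq cK^{-6}$ on each of them that meets our event. The event then has probability at most $K^{O(1)}\delta$. Taking $\delta=K^{-L}$ with $L$ large completes the proof.
\end{proof}

By the Borel--Cantelli lemma, almost surely \eqref{nr} holds for all large $R=2^m$. \emph{We fix a realization with this property and with the property of Lemma~\ref{thin}.} The rest of the construction is deterministic.

A quantity is called \emph{negligible} if it is $O(R^{-j})$ for every $j$. An energy $E\geq\frac14$ is called \emph{regular} if $R\sqrt E\notin Z$. By Lemma~\ref{thin} the irregular energies in $[\frac14,\infty)$ form a set of negligible measure. We write $G=(A-E)^{-1}$ and $G_B=(A_B-E)^{-1}$, and use the same letters for the kernels.

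\begin{Lemma}\label{green}
Let $E$ be regular. Then
\begin{equation}\label{Gdecay}
|G(x,y)|\leq C\sqrt E\,\|G\|\,2^{-|x-y|/R}.
\end{equation}
Let also $E\leq R^j$ for a fixed $j$. Then the following statements hold uniformly in $E,x,y$.
\begin{itemize}
\item[(a)] If $\|G\|\leq R^j$, then $2^{|x-y|/R}G(x,y)$ is negligible for $|x-y|\geq\ell$.
\item[(b)] If $\|G_B\|\leq R^j$, then $G_B(x,y)$ is negligible for $|x-y|\geq\ell$.
\item[(c)] If both bounds hold, then $G(x,y)-G_B(x,y)$ is negligible for $x,y\in[\ell,n-\ell]$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $x\leq y$ we have $G(x,y)=E^{-1/2}\psi_-(x)\psi_+(y)$, where $\psi_\pm$ are solutions decaying at $\pm\infty$ and the vectors $\Psi_\pm=(\psi_\pm,\psi_\pm'/\sqrt E)$ satisfy $\det(\Psi_+,\Psi_-)=1$. Put $s(x,y)=|\Psi_-(x)||\Psi_+(y)|$. Let $I$ and $I'$ be intervals of length $E^{-1/2}$ within distance $CE^{-1/2}$ of $x$ and $y$, respectively, with $I$ to the left of $I'$. The operator $1_IG1_{I'}$ has rank one and norm at least $cs(x,y)/E$. Therefore
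$$
s(x,y)\leq s_*:=CE\|G\|\quad\text{for all }x\leq y .
$$
As $|\Delta|>3$, the Floquet multiplier of $\psi_+$ has modulus less than $\frac12$. So $s(x,y)\leq2s_*2^{-(y-x)/R}$, and \eqref{Gdecay} follows.

The transfer matrix $M$ from $x$ to $z\geq x$ satisfies $\|M\|\leq|\Psi_+(z)||\Psi_-(x)|+|\Psi_-(z)||\Psi_+(x)|$. Hence
$$
s(x,z)\|M\|\leq s(x,z)^2+s(x,x)s(z,z)\leq2s_*^2 .
$$
Take $z=x+\frac12R(R\sqrt E)^{\kappa-1}\leq x+\ell$. Then $\|M\|^{-1}$ is negligible by \eqref{Z}, and so is $s(x,z)$. Since $s(z,z)\geq1$, we have $s(x,y)\leq s(x,z)s(z,y)$ for $y\geq z$. This gives (a). The same argument with the Dirichlet solutions at $0$ and $n$ gives (b), and also $|\partial_yG_B|\leq CE\|G_B\|$. Finally, $G(\cdot,y)-G_B(\cdot,y)$ solves the homogeneous equation on $B$, so
$$
G(x,y)-G_B(x,y)=G(0,y)\,\partial_yG_B(x,0)-G(n,y)\,\partial_yG_B(x,n).
$$
Thus (c) follows from (a).
\end{proof}

\begin{Lemma}\label{mode}
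There are an eigenvalue $\lambda\in[1,E_1]$ of $A_B$ with normalized eigenfunction $\phi$ and a point $x_0\in B$ with $\dist(x_0,\partial B)\geq\ell(\log R)^2$ such that $\phi(x)$ and $\phi'(x)$ are negligible for $|x-x_0|\geq2\ell$.
\end{Lemma}

\begin{proof}
Let $\phi_i$ be the normalized eigenfunctions with eigenvalues in $[1,E_1]$. On their span $\|f\|_\infty\leq C\|f\|_{H^1}\leq C\|f\|$, so $\sum_i\phi_i(x)^2\leq C$. There are at least $n$ of them. Hence one of them, $\phi$, has mass at most $C\ell(\log R)^2/n<\frac12$ within distance $2\ell(\log R)^2$ of $\partial B$. Let $\lambda$ be its eigenvalue. Choose a unit interval $I\subset B$ with $\|1_I\phi\|^2\geq1/n$, call its midpoint $x_0$, and put $I'=\{x\in B:|x-x_0|\geq\ell+1\}$.

Fix a large $j$. For large $R$ there is a regular $E$ with $R^{-j}\leq E-\lambda\leq2R^{-j}$. By \eqref{nr} with $k=1$, the operator $G_B$ differs from $(\lambda-E)^{-1}\langle\cdot,\phi\rangle\phi$ by at most $2K^L$ in norm, and $\|G_B\|\leq R^j$. Since $1_IG_B1_{I'}$ is negligible by Lemma~\ref{green}(b), we obtain
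$$
\|1_I\phi\|\,\|1_{I'}\phi\|\leq2R^{-j}(2K^L+1).
$$
As $j$ is arbitrary, $\|1_{I'}\phi\|$ is negligible, and the differential equation gives the pointwise bounds. The position of $x_0$ follows from the choice of $\phi$.
\end{proof}

We fix $\lambda,\phi,x_0$ and extend $\phi$ by zero to an element of $H^1(\R)$.

\section{The functional analytic framework and a first approximation}\label{sec:frame}

Let $\pm$ be the sign of $\Gamma$ on $B$ and $\gamma=\pm\Gamma/V$. Then $\gamma$ is bounded, and $\gamma\geq c$ on $B$. With a parameter $\tau\in[1,2]$ we put
\begin{equation}\label{omega}
\eta=K^{-L-3},\qquad\omega^2=\lambda\mp\eta\tau,\qquad u(x,t)=\eta^{1/(p-1)}v(x,\omega t).
\end{equation}
Let $\T=\R/2\pi\Z$. Let $\mc H$ be the Hilbert space of functions $v=\sum_{k\in\Nodd}v_k(x)\cos kt$ on $\R\times\T$ with $\|v\|^2=\sum\|v_k\|^2<\infty$, and let $\Pi_N$ be the projection onto the subspace $\mc H_N$ of modes $k\leq N$. Equation \eqref{eq} becomes $Dv=\gamma v^p$, where $D=D(\tau)$ acts on the $k$-th mode by
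\begin{equation}\label{Dk}
D_k=\pm\eta^{-1}(A-k^2\omega^2)=\pm\eta^{-1}(A-k^2\lambda)+k^2\tau .
\end{equation}
We first study the truncated equations
\begin{equation}\label{trunc}
Dv=\Pi_N(\gamma v^p),\qquad v\in\mc H_N ,
\end{equation}
beginning with $N=N_0:=R^{j_0}$. Here $j_0$ is a large integer which depends only on $p$ and is fixed in Section~\ref{sec:it}.

\subsection{Admissible frequencies}

Let $\sigma_1,\sigma_2,\dots$ be the spectral bands of $A$ and
$$
S_k(\tau)=\sum_{i=1}^\infty\frac{\eta^2}{\dist(k^2\omega^2,\sigma_i)^2}.
$$
Let $\mc T_0$ be the set of all $\tau\in[1,2]$ which satisfy:
\begin{itemize}
\item[(T1)] $k^2\omega^2$ is regular for all $k\in\Nodd$;
\item[(T2)] $\sum_{k\in\Nodd}k^{-1/50}S_k(\tau)\leq R^4$;
\item[(T3)] $|\lambda'-k^2\omega^2|\geq\eta d$ for all $\lambda'\in\sigma(A_B)$ and all odd $k\leq N_0$ with $(\lambda',k)\neq(\lambda,1)$.
\end{itemize}
Condition (T1) implies \eqref{gap}, and (T2) implies
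\begin{equation}\label{Dinv}
\|D_k^{-1}\|\leq R^2k^{1/100}.
\end{equation}

\begin{Lemma}\label{meas0}
We have $|[1,2]\setminus\mc T_0|\leq C/n$.
\end{Lemma}

\begin{proof}
As a function of $\tau$, the number $k^2\omega^2/\eta$ moves with speed $k^2$. Since $\sum k^{-2}<\infty$, (T1) fails only on a set of negligible measure.

By Neumann bracketing $\sigma_i$ lies above $c((i-1)/R)^2$. So the bands with $i>CRk$ contribute at most $CRk^{-3}$ to $S_k$. Let $\epsilon_k=R^{-2}k^{-1/100}$. Discard the $\tau$ which violate (T1), and those for which $0<\dist(k^2\omega^2,\sigma_i)<\eta\epsilon_k$ for some $k$ and some $i\leq CRk$. The latter have measure at most $\sum_kCRk\,\epsilon_kk^{-2}\leq C/R$. On the remaining set
$$
\int S_k\,d\tau\leq\frac{CRk}{k^2\epsilon_k}=CR^3k^{-1+1/100}.
$$
By Markov's inequality (T2) fails there on a set of measure at most $C/R$.

For $k\leq K$, \eqref{nr} gives $|\lambda'-k^2\omega^2|\geq\eta(K^3-2K^2)\geq\eta d$ for all $\tau$. A pair $(\lambda',k)$ with $k>K$ excludes a set of measure at most $2d/k^2$, and this set is empty unless $|\lambda'/k^2-\lambda|\leq3\eta$. For $N\leq k<2N$ this leaves at most $CnN$ eigenvalues $\lambda'$, and at most $1+CN\eta$ values of $k$ for each of them. Summing over dyadic $N$, we see that (T3) fails on a set of measure at most $Cnd(K^{-1}+\eta\log N_0)\leq C/n$.
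\end{proof}

\subsection{Weighted estimates}

The bound \eqref{Dinv} is too weak for a perturbation argument. However, the near-resonances which it allows are located far from $x_0$, and we suppress them by the weight
$$
\rho(x)=\min\bigl\{e^{|x-x_0|/\ell},\rho_*\bigr\},\qquad\rho_*=dR^2N_0 .
$$
We use the norms
$$
\nn{v}_\rho=\sum_k\bigl(k^2\|\rho v_k\|+k\|\rho v_k'\|\bigr),\qquad\|f\|_*=\sum_kk^2\|\rho^2f_k\|,
$$
and write $\nn v$ for the first norm with $\rho$ replaced by $1$. Let $Q_j=[jR,(j+1)R]$. Since $|\rho'|\leq\rho$, Sobolev's inequality in $x$ gives
\begin{equation}\label{sob}
\sum_k\|\rho v_k\|_\infty\leq C\nn v_\rho,\qquad
\|v_t\|_\infty+\|v_{tt}\|+\Bigl(\sum_{j\in\Z}\|v\|^2_{L^\infty(Q_j\times\T)}\Bigr)^{1/2}\leq C\nn v .
\end{equation}
In a product of $p$ modes we estimate the factor with the highest frequency in $L^2$ and the others in $L^\infty$. This yields
\begin{equation}\label{prod}
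\|\gamma v^{(1)}\cdots v^{(p)}\|_*\leq C\nn{v^{(1)}}_\rho\cdots\nn{v^{(p)}}_\rho .
\end{equation}
Testing $(A-k^2\omega^2)h$ with $\rho^2h$ gives
\begin{equation}\label{cacc}
\|\rho h'\|\leq C\bigl(k\|\rho h\|+\eta\|\rho D_kh\|\bigr).
\end{equation}
The same holds with $\rho=1$. So for $w\in\mc H_N$ in the domain of $D$,
\begin{equation}\label{graph}
\|w\|_\infty\leq CN^{3/2}(\|w\|+\|Dw\|),\qquad\nn w\leq CN^{5/2}(\|w\|+\|Dw\|).
\end{equation}

Let $P$ be the orthogonal projection of $\mc H$ onto the span of $\phi\cos t$. By Lemma~\ref{mode} we have $\nn{\phi\cos t}_\rho\leq C$, and hence $\nn{Pf}_\rho\leq C\|f\|_*$.

\begin{Lemma}\label{weighted}
Let $\tau\in\mc T_0$ and $H=D^{-1}-\tau^{-1}P$. Then for $f\in\mc H_{N_0}$
$$
\|\rho Hf\|\leq\frac Cd\|\rho^2f\|,\qquad\nn{Hf}_\rho\leq\frac Cd\|f\|_* .
$$
\end{Lemma}

\begin{proof}
Let $H_k$ be the action of $H$ on the $k$-th mode, $k\leq N_0$, and let $H_k^B$ be the corresponding operator with $A_B$ in place of $A$. By (T3) and \eqref{Dinv} we have $\|H_k^B\|\leq1/d$ and $\|H_k\|\leq2\rho_*/d$. All parts of Lemma~\ref{green} apply with $E=k^2\omega^2$.

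Divide $\R$ into intervals of length $\ell$, and decompose $\rho H_k\rho^{-2}$ into the blocks $1_I\rho H_k\rho^{-2}1_{I'}$. By Lemma~\ref{green}(a), Lemma~\ref{mode} and Schur's test, the sum of all blocks with $\dist(I,I')\geq4\ell$ is negligible; note that $\rho_*$ is bounded by a fixed power of $R$. The other blocks form a bounded number of diagonals, so it suffices to estimate each of them. For such a block $\rho$ varies by a bounded factor on $I\cup I'$. If $\rho=\rho_*$ on $I\cup I'$, its norm is at most $\|H_k\|/\rho_*\leq2/d$. Otherwise $I\cup I'$ lies within distance $C\ell\log R$ of $x_0$, hence in $[\ell,n-\ell]$. By Lemma~\ref{green}(c) we may then replace $H_k$ by $H_k^B$. Altogether $\|\rho H_k\rho^{-2}\|\leq C/d$, which proves the first estimate.

The second follows from \eqref{cacc} and $\eta\leq1/d$. Indeed $D_kH_kf_k=f_k$ for $k\geq3$. For $k=1$ we have $D_1H_1f_1=f_1-\langle f_1,\phi\rangle\phi$ up to two point masses on $\partial B$. Their size is a negligible multiple of $\|f_1\|$, and they are absorbed in the proof of \eqref{cacc}.
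\end{proof}

\subsection{The first approximation}

Define $a=a(\tau)>0$, $v^0=v^0(\tau)$ and $W^0=W^0(\tau)$ by
$$
a^{p-1}\int\gamma\phi^{p+1}V\,dx\cdot\frac1\pi\int_\T\cos^{p+1}t\,dt=\tau,\qquad v^0=a\phi\cos t,\qquad W^0=p\gamma(v^0)^{p-1}.
$$
Then $v^0=\tau^{-1}P(\gamma(v^0)^p)$. H\"older's inequality on $B$ and $\|\phi\|_\infty\leq C$ give $c\leq a\leq C\sqrt n$. A \emph{potential} means a bounded real function on $\R\times\T$ which is even and $\pi$-periodic in $t$. Multiplication by a potential is a self-adjoint operator in $\mc H$.

\begin{Lemma}\label{first}
Let $\tau\in\mc T_0$. Then \eqref{trunc} with $N=N_0$ has a solution $v$ with $\nn{v-v^0}_\rho\leq Cn^{-2p}$. If $W$ is a potential with $\|\rho^2(W-W^0)\|_\infty\leq n^{-p}$, then on $\mc H_{N_0}$
$$
\|(D-\Pi_{N_0}W)^{-1}\|\leq Cn^{p/2}R^2N_0^{1/100}.
$$
\end{Lemma}

\begin{proof}
The operator $S=\tau^{-1}PW^0$ has rank one and satisfies $Sv^0=pv^0$. So $S^2=pS$ and $(1-S)^{-1}=1-S/(p-1)$. This inverse is bounded by $Cn^{p/2}$ both for $\nn\cdot_\rho$ and for $\|\cdot\|$. With $v=v^0+w$, equation \eqref{trunc} reads
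$$
w=(1-S)^{-1}\Bigl[\tau^{-1}P\bigl(\gamma v^p-\gamma(v^0)^p-W^0w\bigr)+H\Pi_{N_0}(\gamma v^p)\Bigr].
$$
For $\nn w_\rho\leq1$, \eqref{prod} and Lemma~\ref{weighted} bound the right-hand side by $Cn^p(\nn w_\rho^2+1/d)$. On a ball of radius $\delta\leq1$ its Lipschitz constant is at most $Cn^p(\delta+1/d)$. As $d=n^{3p}$, it is a contraction of a ball of radius $Cn^{-2p}$.

For the second claim write $D-\Pi_{N_0}W=D(1-D^{-1}\Pi_{N_0}W)$. In the operator norm of $\mc H_{N_0}$,
$$
\|D^{-1}\Pi_{N_0}W-S\|\leq\|W-W^0\|_\infty+\frac Cd\|\rho^2W\|_\infty\leq Cn^{-p}.
$$
A Neumann series and \eqref{Dinv} finish the proof.
\end{proof}

\section{Removal of the truncation}\label{sec:it}

The small divisors in \eqref{Dinv} cost only a small fraction of a derivative. This is the reason why bounds in the operator norm of $\mc H$ suffice for the following iteration. In this section $R^C$ denotes powers whose exponents depend only on $p$ and not on $j_0$. Only finitely many of them occur, and we choose $j_0$ so large that each is at most $N_0^{1/100}$.

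\begin{Theorem}\label{iteration}
For large $R$ there is a set $\mc T\subset\mc T_0$ with $|\mc T_0\setminus\mc T|\leq1/R$ such that for every $\tau\in\mc T$ the number $\omega$ in \eqref{omega} is the frequency of a gap breather. This breather has the regularity stated in Corollary~\ref{reg}.
\end{Theorem}

\begin{proof}
Let $N$ run through the numbers $2^{32i}N_0$, $i\in\N_0$, and let $N'=2^{32}N$ be the successor of $N$. We construct decreasing Borel sets $\mc T_N$, starting with $\mc T_{N_0}=\mc T_0$, and solutions $v_N(\tau)$ of \eqref{trunc} for $\tau\in\mc T_N$. They are Borel functions of $\tau$, being limits of Picard iterations. With $W_N=p\gamma v_N^{p-1}$ and $\mc L_N=D-\Pi_NW_N$ they will satisfy:
\begin{itemize}
\item[(I1)] $\nn{v_N}\leq R-1/N$;
\item[(I2)] $\|\mc L_N^{-1}\|\leq N^{1/8}$ on $\mc H_N$;
\item[(I3)] $\|v_N(\tau)-v_N(\tilde\tau)\|_\infty\leq N^{-1/4}$ if $\tau,\tilde\tau\in\mc T_N$ and $|\tau-\tilde\tau|\leq N^{-2}$.
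\end{itemize}

\emph{Step 1: the start.} Suppose that (I1) holds, and let $\tau,\tilde\tau$ be as in (I3). By \eqref{Dk}, the difference $w=v_N(\tau)-v_N(\tilde\tau)$ satisfies
$$
(D(\tau)-\Pi_N\bar W)w=(\tau-\tilde\tau)\,\partial_t^2v_N(\tilde\tau),\qquad\bar W=p\gamma\int_0^1\bigl(v_N(\tilde\tau)+sw\bigr)^{p-1}ds .
$$
If we know that
\begin{equation}\label{Wbar}
\|(D(\tau)-\Pi_N\bar W)^{-1}\|\leq2N^{1/8},
\end{equation}
then $\|w\|+\|D(\tau)w\|\leq R^CN^{1/8-2}$. By \eqref{graph} we get $\|w\|_\infty\leq R^CN^{-3/8}\leq N^{-1/4}$. So (I3) follows from \eqref{Wbar}.

For $N=N_0$ we take the solution from Lemma~\ref{first}. It satisfies (I1) because $\nn{v^0}\leq C\sqrt n$. Both $v_N(\tau)$ and $v_N(\tilde\tau)$ lie within $Cn^{-2p}$ of $v^0(\tau)$ in the norm $\nn\cdot_\rho$. Hence $W_N(\tau)$ and $\bar W$ satisfy the hypothesis of Lemma~\ref{first}, which gives (I2) and \eqref{Wbar}.

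Now assume (I1)--(I3) for some $N$. Put $\epsilon=(N')^{-1/8}=\frac1{16}N^{-1/8}$. Let $\mc T_{N'}$ be the set of all $\tau\in\mc T_N$ for which the self-adjoint operator
$$
\mc L'(\tau)=D(\tau)-\Pi_{N'}W_N(\tau)\quad\text{on }\mc H_{N'}
$$
has no spectrum in $[-2\epsilon,2\epsilon]$.

\emph{Step 2: the residual.} Write $v=v_N$ and differentiate \eqref{trunc} an even number $s\geq2$ of times in $t$. This gives
$$
\mc L_N\partial_t^sv=\Pi_N\gamma\bigl(\partial_t^s(v^p)-pv^{p-1}\partial_t^sv\bigr).
$$
Each product in the bracket has $i\geq2$ differentiated factors. These are derivatives of $v_t$ of total order $s-i\leq s-2$. We apply the Gagliardo--Nirenberg inequality on $\T$ to $v_t$ and integrate in $x$. By \eqref{sob} and (I1), the right-hand side then has norm at most $C_sR^C\|\partial_t^{s-1}v\|$. With (I2) and interpolation,
$$
\|\partial_t^sv\|\leq C_sN^{1/5}\|\partial_t^sv\|^{1-1/s}\|v\|^{1/s},\qquad\text{hence}\qquad\|\partial_t^sv\|\leq C_sRN^{s/5}.
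$$
Moreover $\|\partial_t^s(v^p)\|\leq C_s\|v\|_\infty^{p-1}\|\partial_t^sv\|$. Therefore the residual $f_N=(\Pi_{N'}-\Pi_N)(\gamma v^p)$ satisfies
\begin{equation}\label{tail}
\|f_N\|\leq C_sN^{1-4s/5}\quad\text{for all even }s\geq2 .
\end{equation}
The choice $s=16$ gives $\|f_N\|\leq N^{-11}$ for large $R$.

\emph{Step 3: the correction.} Let $\tau\in\mc T_{N'}$. By \eqref{graph} we have $\nn{(\mc L')^{-1}f}\leq N^3\|f\|$. The function $v_{N'}=v_N+w$ solves the truncated equation in $\mc H_{N'}$ if
$$
w=(\mc L')^{-1}\Bigl[f_N+\Pi_{N'}\bigl(\gamma(v_N+w)^p-\gamma v_N^p-W_Nw\bigr)\Bigr].
$$
For $\nn w\leq1$ the last term has norm at most $R^C\nn w^2$, with the corresponding Lipschitz bound. So the right-hand side is a contraction of the ball $\nn w\leq N^{-7}$, and its fixed point satisfies
\begin{equation}\label{incr}
\nn{v_{N'}-v_N}\leq2N^3\|f_N\|\leq N^{-7}.
\end{equation}
This gives (I1) for $N'$. It also gives (I2), since $\|W_{N'}-W_N\|_\infty\leq\epsilon$. For $\tau,\tilde\tau\in\mc T_{N'}$ with $|\tau-\tilde\tau|\leq(N')^{-2}$, (I3) for $N$ and \eqref{incr} show that the new $\bar W$ satisfies $\|\bar W-W_{N'}(\tau)\|_\infty\leq R^CN^{-1/4}\leq\epsilon/2$. Hence \eqref{Wbar} and (I3) hold for $N'$.

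\emph{Step 4: the excluded parameters.} We claim that
\begin{equation}\label{loss}
|\mc T_N\setminus\mc T_{N'}|\leq N^{-1/20}.
\end{equation}
Let $\delta=R^{-2}(N')^{-1/100}$, so that $3\epsilon\leq\delta/8$. Cover $[1,2]$ by at most $CN^2/\delta$ intervals of length $\delta/(8N'^2)$. Let $J$ be one of them which contains a point $\tau_*\in\mc T_N$. We freeze the potential $W_*=W_N(\tau_*)$ and consider the affine family
$$
\mc M(\tau)=D(\tau)-\Pi_{N'}W_*=\mc M(\tau_*)-(\tau-\tau_*)\partial_t^2\quad\text{on }\mc H_{N'},\qquad\tau\in J .
$$
By (I3),
\begin{equation}\label{freeze}
\|W_N(\tau)-W_*\|_\infty\leq R^CN^{-1/4}\leq\epsilon\quad\text{for }\tau\in J\cap\mc T_N .
\end{equation}
So for $\tau\in J\cap(\mc T_N\setminus\mc T_{N'})$ the operator $\mc M(\tau)$ has spectrum in $[-3\epsilon,3\epsilon]$.

By the Floquet--Bloch decomposition, the squared Hilbert--Schmidt norm of $1_{Q_j}D_k^{-1}$ is the average, over the quasimomentum, of the traces of the fibres of $D_k^{-2}$. It is therefore at most $S_k$. With \eqref{sob} and (T2) we obtain
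\begin{equation}\label{HS}
\|W_*D(\tau_*)^{-1}\Pi_{N'}\|_{HS}^2\leq\sum_{j\in\Z}\|W_*\|^2_{L^\infty(Q_j\times\T)}\sum_{k\leq N'}S_k(\tau_*)\leq R^CN^{1/50}.
\end{equation}
In particular $W_*$ is a relatively compact perturbation. By \eqref{Dinv} we have $\|D(\tau_*)^{-1}\|\leq1/\delta$ on $\mc H_{N'}$. So for $\tau\in J$ the spectrum of $\mc M(\tau)$ in $[-\delta/2,\delta/2]$ consists of finitely many eigenvalues. They form analytic branches $\mu(\tau)$ with normalized eigenvectors $w$, and
$$
0\leq\mu'(\tau)=\|w_t\|^2\leq N'^2 .
$$
A branch which meets $[-3\epsilon,3\epsilon]$ thus stays in $[-\delta/4,\delta/4]$ on all of $J$. At $\tau_*$ its eigenvector satisfies $w=D^{-1}\Pi_{N'}W_*w+\mu D^{-1}w$, so $\|D^{-1}\Pi_{N'}W_*w\|\geq\frac34$. These eigenvectors can be chosen orthonormal. By \eqref{HS} there are at most $R^CN^{1/50}$ such branches.

Next we show that the branches move fast at the relevant parameters. Let $\tau\in J\cap\mc T_N$ and $|\mu(\tau)|\leq3\epsilon$. Take an even function $\chi_0\in C_c^\infty(-1,1)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $[-\frac12,\frac12]$, and let $\chi$ be the Fourier multiplier $\chi_0(k/N)$. It is a convolution in $t$ with a kernel whose first absolute moment is $O(1/N)$. Hence $\|[\chi,W_*]\|\leq C\|\partial_tW_*\|_\infty/N\leq R^C/N$. We have
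$$
\mc L_N(\tau)\chi w=\mu\chi w+\Pi_N[\chi,W_*]w+\Pi_N\bigl(W_*-W_N(\tau)\bigr)\chi w .
$$
By (I2) and \eqref{freeze} it follows that $\|\chi w\|\leq N^{1/8}(3\epsilon+R^CN^{-1/4})\leq\frac12$. So three quarters of $\|w\|^2$ lie in the modes $k>N/2$, and $\mu'(\tau)\geq N^2/8$.

Since each branch is monotone, it excludes a subset of $J\cap\mc T_N$ of measure at most $C\epsilon/N^2$. Summing over branches and intervals, we get
$$
|\mc T_N\setminus\mc T_{N'}|\leq R^CN^{1/50}\,\epsilon/\delta\leq R^CN^{1/50+1/100-1/8}\leq N^{-1/20}.
$$
This proves \eqref{loss}.

\emph{Step 5: the limit.} Let $\mc T=\bigcap_N\mc T_N$. By \eqref{loss} we have $|\mc T_0\setminus\mc T|\leq1/R$. Fix $\tau\in\mc T$. By \eqref{tail} and \eqref{incr} the increments $v_{N'}-v_N\in\mc H_{N'}$ decay faster than any power of $N$. So $v_N$ converges to a function $v$ with $\sum_kk^s\|v_k\|_{H^1}<\infty$ for all $s$, and $Dv=\gamma v^p$. The equation expresses $v_{xx}$ in terms of $v$ and $v_{tt}$. Hence $\partial_t^sv\in H^2\cap W^{2,\infty}$ for all $s$. Moreover $v_1\neq0$, because $\|v_1-a\phi\|\to0$ as $R\to\infty$ while $a\geq c$.

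It remains to prove exponential decay, and here constants may depend on $R$ and $v$. The function $b(x)=\sup_t|v(x,t)|$ is bounded and tends to $0$ as $|x|\to\infty$. By the Gagliardo--Nirenberg inequality on $\T$,
$$
|(v^p)_k(y)|\leq Ck^{-4}b(y)^{p-1}\|\partial_t^4v\|_\infty\leq Ck^{-4}b(y)^2 .
$$
By \eqref{Gdecay} and \eqref{Dinv} the kernel of $D_k^{-1}$ is bounded by $Ck^22^{-|x-y|/R}$. Summing over $k$ yields
$$
b(x)\leq C\int2^{-|x-y|/R}\,b(y)^2\,dy .
$$
The weights $e_j(x)=\min\{2^{|x|/(2R)},j\}$ satisfy $e_j(x)\leq2^{|x-y|/(2R)}e_j(y)$. As $b$ is small outside a compact set, we obtain
$$
\sup e_jb\leq C\sup e_jb^2\leq\tfrac12\sup e_jb+C
$$
uniformly in $j$. Thus $b(x)\leq C2^{-|x|/(2R)}$. Together with (T1) this shows that \eqref{omega} defines a gap breather.
\end{proof}

We now return to the original units.

\medskip

\noindent\textit{Proof of Theorem~\ref{main2}.}
Let $I_m$ be the image of $[1,2]$ under $\tau\mapsto R\omega$, where $R=2^m$. The derivative of this map has modulus comparable to $R\eta$. So $I_m\subset[R/2,CR]$ and $|I_m|\geq cR\eta$. Lemma~\ref{meas0} and Theorem~\ref{iteration} give $|I_m\setminus\mc F(V)|\leq C|I_m|/n$.

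Finally $\eta=n^{-L'}$ with $L'=(3p+2)(L+3)$. If $r<r_0:=1/(2L')$, we can choose $2r<\kappa<\kappa'<1/L'$. Then $R\eta\to\infty$.\qed

\medskip

\noindent\textit{Proof of Theorem~\ref{main}(a)--(c) and Corollary~\ref{reg}.}
We first check measurability. For $j\in\N$ consider the pairs $(\log V,\omega)\in C_{\per}\times(0,\infty)$ which admit a solution of the form \eqref{ansatz} with Lipschitz constant at most $j$, with $|u|\leq je^{-|x|/j}$ and with $\|u_1\|_\infty\geq1/j$. By the Arzel\`a--Ascoli theorem they form a closed set. Condition \eqref{gap} is a countable intersection of open conditions. So the set of all $(\log V,\omega)$ with $\omega\in\mc F(V)$ is Borel. By Fubini's theorem all sets of media below are Borel as well. The law of $\xi$ has compact support in $C_{\per}$ and in $C^{r'}_{\per}$ for every $r'<r$.

(c) Apply Theorem~\ref{main2} with an exponent between the given $r$ and $\frac12$. Since $V_0$ is arbitrary, the law of $\xi$ is a measure $\mu$ as required for prevalence.

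(b) Apply Theorem~\ref{main2} with $r<r_0$ and fix a realization for which it holds. Let $a>0$, and let $m$ be so large that $|I_m|\geq4a$. Every $\omega\in[a,2a]$ has at least $|I_m|/(4a)$ integer multiples in $I_m$. On the other hand,
$$
\int_a^{2a}\#\{j\in\N:j\omega\in I_m\setminus\mc F(V)\}\,d\omega\leq\sum_{2^{m-2}/a\leq j\leq C2^m/a}\frac{|I_m\setminus\mc F(V)|}{j}\leq C2^{-cm}|I_m| .
$$
So the set of $\omega\in[a,2a]$ with no multiple in $I_m\cap\mc F(V)$ has measure at most $Ca2^{-cm}$. By the Borel--Cantelli lemma, almost every $\omega>0$ satisfies
\begin{equation}\label{multiples}
j\omega\in\mc F(V)\quad\text{for infinitely many }j\in\N .
\end{equation}
The corresponding breathers are distinct and have period $T=2\pi/\omega$. Since $V_0$ is arbitrary, (b) follows.

(a) Let $\omega=2\pi/T$, and let $X_*$ be uniformly distributed on $[-1,1]$ and independent of $\xi$. Rescaling time gives $\mc F(e^sV)=e^{-s/2}\mc F(V)$. So \eqref{multiples} holds for the pair $(V_0e^{\xi+X_*},\omega)$ exactly if it holds for the pair $(V_0e^\xi,e^{X_*/2}\omega)$. By the proof of (b) and Fubini's theorem this happens almost surely, for every $V_0$. We take for $\mu$ the law of $\xi+X_*$.

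All these breathers come from Theorem~\ref{iteration}, so Corollary~\ref{reg} holds.\qed

\section{Appendix}

\subsection*{Proof of Theorem~\ref{main}(d)}

Let $q=0$ and $V\in C^r_{\per}$ with $V>0$. We may assume $\frac12<r<1$. Let $h(z)\geq0$ be the logarithm of the modulus of the larger Floquet multiplier of \eqref{ode} with $\Omega=z$. This function is continuous in the closed upper half-plane, and positive and harmonic in its interior.

For $z=iy$ with $y\geq1$ let $f$ be the logarithmic derivative of the growing Floquet solution, which has no zeros. Then $f$ is periodic, $f'=y^2V-f^2$ and $h(iy)=\int_0^1f\,dx>0$. Since $f'>0$ at every zero of $f$, periodicity forces $f>0$. At the extrema of $f$ we have $f=y\sqrt V$, so $cy\leq f\leq Cy$. With $b=f+y\sqrt V$ the equation reads $f'=-b(f-y\sqrt V)$. Hence
$$
f(x)=\int_{-\infty}^xb(s)\,e^{-\int_s^xb}\,y\sqrt{V(s)}\,ds,\qquad\text{and so}\qquad|f-y\sqrt V|\leq Cy^{1-r}.
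$$
From $\int_0^1f'/f\,dx=0$ we get $\int_0^1f\,dx=\int_0^1y^2V/f\,dx$. Therefore
$$
h(iy)-y\int_0^1\sqrt V\,dx=\int_0^1\frac{(f-y\sqrt V)^2}{2f}\,dx=O(y^{1-2r}).
$$
By the Poisson representation of positive harmonic functions, the left-hand side equals $\frac1\pi\int_\R\frac{y\,h(t)}{t^2+y^2}\,dt$. Consequently
\begin{equation}\label{hmean}
\int_0^yh(t)\,dt\leq Cy^{2-2r}=o(y).
\end{equation}

The discriminant has the product expansion $\Delta(\Omega)=2\prod_j(1-\Omega^2/\mu_j^2)$, where $0<\mu_1<\mu_2<\dots$ and each band contains one $\mu_j^2$. Let $s_j=\mu_{j+1}-\mu_j$, and let $g_j$ be the length, in the variable $\Omega$, of the gap between $\mu_j$ and $\mu_{j+1}$. On this gap $h\geq\log|\Delta/2|$. The function $\log|\Delta/2|$ vanishes at both ends of the gap, and its second derivative is at most $-s_j^{-2}$. So the integral of $h$ over the gap is at least $g_j^3/(12s_j^2)$. For $y=\mu_J$, H\"older's inequality and \eqref{hmean} give
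$$
\sum_{j<J}g_j\leq\Bigl(\sum_{j<J}\frac{g_j^3}{s_j^2}\Bigr)^{1/3}\Bigl(\sum_{j<J}s_j\Bigr)^{2/3}=o(y)\qquad(J\to\infty).
$$
Let $\mc G$ be the set of all $\omega\in[a,2a]$ which satisfy \eqref{gap}, where $a>0$ is fixed. Choose an odd $k\in[y/(4a),y/(2a)]$. Then $k\mc G$ is contained in the gaps below $y$. Hence $k|\mc G|=o(y)$, and so $|\mc G|=0$. As $a$ is arbitrary, $\mc F(V)$ is a null set.\qed

\end{document}
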